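\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\N{\mathbb N}
\def\P{\mathbb P}\def\E{\mathbb E}\def\F{\mathcal F}
\def\Ru{\mathcal R}\def\1{\mathbf 1}\def\kk{\mathsf k}
\def\Ctem{\mathcal C^{\mathrm{tem}}}\def\eps{\varepsilon}

\title[Extinction thresholds and the long range contact process]{Extinction Thresholds of Stochastic Reaction--Diffusion Equations and the Critical Value of the Long Range Contact Process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the critical birth rate of the one-dimensional contact process with range $R$ is $1+(\theta_c+o(1))R^{-2/3}$, where $\theta_c$ is the extinction threshold of the KPP equation with branching noise. This was conjectured by Durrett and Perkins.

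The proof rests on a theorem about the limiting equation: it dies out at its threshold, decays exponentially below it, and satisfies a finite-size criterion above it. The same holds for equations with concave drift and Wright--Fisher noise with frequency-dependent variance, provided they are unique in law. We obtain these properties from a chain of colonies that is designed to have the right one-step mean and variance.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The contact process is the basic lattice model of a population that can either persist or die out. Its critical birth rate $\lambda_c(R)$ is not known explicitly, but it tends to $1$ as the range $R$ of the interaction grows. In one dimension, Bramson, Durrett and Swindle~\cite{BDS} proved that $\lambda_c(R)-1$ is of order $R^{-2/3}$. Mueller and Tribe~\cite{MT95} showed that for the birth rate $1+\theta R^{-2/3}$ the rescaled density converges to the solution of
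\begin{equation}\label{eq:MT}
\partial_tu=\tfrac16\partial_x^2u+\theta u-u^2+\sqrt{2u}\,\dot W .
\end{equation}
They also found a threshold $\theta_c\in(0,\infty)$ below which solutions of~\eqref{eq:MT} die out and above which they can survive~\cite{MT94}. Durrett and Perkins~\cite{DP} conjectured that the two thresholds match:
\begin{equation}\label{eq:conj}
\lambda_c(R)-1\sim\theta_cR^{-2/3}\qquad\text{as }R\to\infty .
\end{equation}

Convergence on bounded time intervals does not decide~\eqref{eq:conj}, because survival is a statement about all times. One needs to know that each phase of~\eqref{eq:MT} can be recognized in finite time.

Our starting point is an idea of Gonz\'alez Casanova and Yang~\cite{GCY}. They showed that the scaling limit of a line of colonies, coupled by migration, is determined by the one-step mean and variance of the update inside a single colony, and that this variance may depend on the local frequency. They used this to construct particle approximations of given equations. We use it as a freedom of choice. Among all updates with the right mean and variance we pick one that is monotone, preserves concavity and takes continuous values. We study the long-time behavior of the resulting chain uniformly in the mesh, pass to the equation, and only then return to the contact process.

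The main result is the proof of~\eqref{eq:conj}, see Theorem~\ref{thm:contact}. It follows from Theorem~\ref{thm:main}, which describes the extinction transition of~\eqref{eq:MT} and of a class of equations with frequency-dependent variance. In particular, the solution of~\eqref{eq:MT} dies out at $\theta_c$. The proof of Theorem~\ref{thm:main} uses neither a dual process nor a percolation representation of the equation.

\paragraph{Related work.}
Durrett and Perkins~\cite{DP} found the sharp asymptotics of $\lambda_c(R)$ in dimensions $d\ge2$, where the scaling limit is a super-Brownian motion and the threshold is explicit. For~\eqref{eq:MT}, Tribe~\cite{Tri} constructed travelling waves, Horridge and Tribe~\cite{HT} studied stationary laws, and Kliem~\cite{Kli} proved that fronts have positive speed when $\theta>\theta_c$. We know of no earlier proof of~\eqref{eq:conj} or of Theorem~\ref{thm:main}.

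For a fixed contact process, extinction at criticality and exponential decay are due to Bezuidenhout and Grimmett~\cite{BG90,BG91}. Bezuidenhout and Gray~\cite{BGr} extended the first result to attractive spin systems. Section~\ref{sec:block} follows the plan of~\cite{BG90}, including its square root trick and its steering of seeds. What has to be added is that all scales stay bounded as the mesh vanishes. Section~\ref{sec:decay} adapts an idea of Swart~\cite{Swa}, who exponentiated a harmonic function of the contact process and paid for the variance with a change of parameter. We replace additivity in his argument by concavity. The preservation of cones of convex or concave functionals goes back to Cox, Fleischmann and Greven~\cite{CFG}, and to Hutzenthaler and Wakolbinger~\cite{HW} for concave drifts.

Section~\ref{sec:setup} states the results, and Section~\ref{sec:colony} constructs the colony chain. Section~\ref{sec:contact} deduces Theorem~\ref{thm:contact} from Theorem~\ref{thm:main}. The other sections prove Theorem~\ref{thm:main}. After the preliminaries in Section~\ref{sec:prelim}, Section~\ref{sec:moments} shows how a small mass creates a prescribed profile. Sections~\ref{sec:decay} and~\ref{sec:block} treat the two phases. Two technical estimates are proved in the appendix.

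\paragraph{Motivational example:}
The following informal comparison explains the change of model.

\begin{example}[Two models with the same mean and variance]
Consider the rescaled contact process on a short interval of length $h$ where its density is $y$. Apart from migration, in time $h^2$ the density changes by about $h^2(\theta y-y^2)$ on average, with variance about $2hy$. A single colony that runs the diffusion
\[
dY=(\theta Y-Y^2)\,dt+\sqrt{2Y/h}\,dB
\]
for time $h^2$ has the same two numbers. The argument of~\cite{BG90} needs one fixed symmetric configuration that reappears with probability bounded below. For the contact process, the probability of covering a given macroscopic set of sites vanishes as $R\to\infty$. For the colonies, the probability of lying above a suitable fixed profile stays positive as $h\to0$.
\end{example}

\section{Setup and main result}\label{sec:setup}

We write $\Ctem$ for the continuous functions on $\R$ with $\sup_xe^{-q|x|}|f(x)|<\infty$ for all $q>0$, with the topology given by these norms. Solutions of SPDEs are weak solutions with continuous paths in $\Ctem$.

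\subsection{The long range contact process}
In the contact process on $\Z$ with range $R$ and birth rate $\lambda$, each particle dies at rate $1$. At rate $\lambda$ it sends an offspring to a uniformly chosen site at distance between $1$ and $R$. Births onto occupied sites are suppressed. The critical value $\lambda_c(R)$ is the infimum of those $\lambda$ for which a single particle survives with positive probability.

Put $n=R^{2/3}$ and $\lambda=1+\theta/n$. Speed up time by $n$ and place the process $\xi$ on $n^{-2}\Z$, so that $x\sim y$ means $0<|x-y|\le n^{-1/2}$. In the graphical representation, each site carries death marks at rate $n$, and each ordered pair of neighbors carries arrows at rate $(n+\theta)/(2R)$. The process is additive and self-dual. It is dominated by the branching random walk in which no birth is suppressed. Its approximate density is the linear interpolation of
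\[
\rho(\xi)(x)=\frac1{2\sqrt n}\sum_{y\sim x}\xi(y).
\]

\begin{thm}[{\cite[Theorem 1]{MT95}}]\label{thm:MT}
If $\rho(\xi_0)\to u_0$ in $\Ctem$ as $R\to\infty$, then $\rho(\xi)$ converges in law in $\mathcal D(\R_+;\Ctem)$ to the solution of~\eqref{eq:MT} started from $u_0$.
\end{thm}

In~\cite{MT95} the parameter $n$ is an integer, which plays no role in the proof.

\subsection{Main result: the critical value}

\begin{thm}\label{thm:contact}
Let $\theta_c$ be the extinction threshold of~\eqref{eq:MT}. Then
\[
\lim_{R\to\infty}R^{2/3}\bigl(\lambda_c(R)-1\bigr)=\theta_c .
\]
\end{thm}

\subsection{A general result on the extinction threshold}
Consider
\begin{equation}\label{eq:spde}
\partial_tu=\tfrac16\partial_x^2u+b(u)+\sqrt{a(u)}\,\dot W,\qquad b(u)=\theta u-g(u),\qquad\theta\in\Theta,
\end{equation}
in one of the following two cases.
\begin{itemize}
\item[(I)] $u\ge0$, $g(u)=u^2$, $a(u)=2u$ and $\Theta=\R$. This is~\eqref{eq:MT}, which is unique in law~\cite{Tri}.
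\item[(II)] $u\in[0,1]$, $g$ is smooth and convex with $g(0)=g'(0)=0$, and $\Theta=(-\infty,g(1))$. The variance is $a(u)=\sigma(u)u(1-u)$ with $\sigma$ smooth and strictly positive. We assume uniqueness in law for all $\theta\in\Theta$ and all continuous initial data.
\end{itemize}
Initial data are bounded and Lipschitz. We call them \emph{finite} if they are nonzero and compactly supported. For finite data, let
\[
M_t=\int u_t(x)\,dx,\qquad V_\theta(u_0)=\P(M_t\to\infty).
\]
Fix a finite datum $u^*$ with $\1_{[-1,2]}\le u^*\le1$.

\begin{definition}[Combs]
A \emph{comb} of height $\eta\le1$, half-width $w$ and spacing $D>2w$ is a function $G$ of the following form, and $G^\circ$ is its Lipschitz version:
\[
G=\eta\sum_{|i|\le k}\1_{[iD-w,\,iD+w]},\qquad G^\circ(x)=\frac{\eta}{30}\sum_{|i|\le k}\Bigl(1-\frac{|x-iD|}{w}\Bigr)_+ .
\]
A function $u$ \emph{contains $G$ at $y$} if $u\ge G(\cdot-y)$.
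\end{definition}

\begin{thm}\label{thm:main}
In cases (I) and (II) there is $\theta_c\in[0,\sup\Theta]$ such that the following hold for $\theta\in\Theta$.
\begin{itemize}
\item[(a)] For finite data, $M_t$ tends to $0$ or to $\infty$ almost surely, and $V_\theta(u_0)>0$ if and only if $\theta>\theta_c$. If $\theta_c\in\Theta$, then $V_\theta(u_0)\to0$ as $\theta\downarrow\theta_c$.
\item[(b)] If $\theta<\theta_c$, there are $c,C>0$ such that, for all data,
\[
\E M_t\le Ce^{-ct}M_0,\qquad \sup_x\E u_t(x)\le Ce^{-ct}\|u_0\|_\infty .
\]
\item[(c)] There is $c>0$ such that $V_\theta(u^*)\ge c(\theta-\theta_c)$ for $\theta>\theta_c$ close to $\theta_c$.
\item[(d)] If $\theta>\theta_c$, there are $\eta,w,C_0>0$ with the following property. For every $\eps>0$ there are a comb $G$ of height $\eta$ and half-width $w$, and pairs $(\ell,T)$ with $\ell$ arbitrarily large and $1\le T\le C_0\ell$, such that the solution started from $G^\circ$ satisfies
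\[
\P\bigl(u_T\text{ contains $G$ at some point of }[i\ell,(i+1)\ell]\text{ for each }i=-4,\dots,3\bigr)\ge1-\eps .
\]
\end{itemize}
\end{thm}

\begin{remark}
In case (I), comparison with Feller's branching diffusion gives $\P(M_{t+1}=0\mid\F_t)\ge e^{-CM_t}$. So $M_t\to0$ is the same as extinction in finite time, and $\theta_c$ is the threshold of~\cite{MT94}, written in the units of~\eqref{eq:MT}.
\end{remark}

\begin{remark}
The uniqueness assumption in (II) holds when $\sigma$ is constant~\cite{Shi88,KT}, and in the class of Athreya and Tribe~\cite{AT}. For $g(u)=su^2$ and $\theta=s-\mu$, the equation describes an allele with selective advantage $s$ that is lost by mutation at rate $\mu$. We do not address whether $\theta_c<g(1)$ for every equation of type (II).
\end{remark}

\section{A colony construction}\label{sec:colony}

Let $h\in2^{-\N}$ be the mesh. Colonies sit on $h\Z$, and times belong to $h^2\Z_+$. All fixed lengths and times chosen below are dyadic, so they lie on these grids when $h$ is small. Colonies take values in $[0,K]$. In case (II) we take $K=1$. In case (I) we take $K=K_h\to\infty$ slowly, and we replace $a$ by $2y(1-y/K)$.

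The parameter $\theta$ ranges over a compact subset of $\Theta$. Constants $c,C>0$ may change from line to line. They are uniform in $\theta$ and in small $h$. In both cases $b$ is concave, and there is a constant $\gamma\ge1$ such that on $[0,K]$
\begin{equation}\label{eq:H}
-C(y+y^2)\le b(y)\le Cy-y^2,\qquad cy-Cy^2\le a(y)\le Cy,\qquad b(y)-\tfrac\gamma2a(y)\le-cy .
\end{equation}
The last inequality holds because $b(y)/y$ is negative and bounded away from $0$ wherever $a(y)/y$ is small.

\begin{definition}[Update operator and chain]
Let $\Ru(y)$ have the law of $Y_{h^2}$, where
\begin{equation}\label{eq:Y}
dY=b(Y)\,dt+\sqrt{a(Y)/h}\,dB,\qquad Y_0=y .
\end{equation}
Let $Q(y,\cdot)$ be its quantile function, and let $U_{t,x}$ be independent uniform variables. The \emph{chain} is
\[
u_{t+h^2}(x)=Q\bigl(Pu_t(x),U_{t,x}\bigr),\qquad Pu(x)=\tfrac16u(x-h)+\tfrac23u(x)+\tfrac16u(x+h).
\]
The chain \emph{confined to} an interval $I$ is defined with $\1_IPu_t$ in place of $Pu_t$. We write $\kk_t$ for the total mass removed in this way before time $t$.
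\end{definition}

On the lattice, $\langle u,\phi\rangle=h\sum_xu(x)\phi(x)$, $M(u)=\langle u,1\rangle$ and $P_t=P^{t/h^2}$. Both on the lattice and on $\R$, let $m_j(u)$ be the mass in the cell $[j,j+1)$, and put
\[
Z(u)=\sum_{j\in\Z}\min(1,m_j(u)).
\]
By the comparison theorem for~\eqref{eq:Y}, $Q$ is nondecreasing in both arguments and in $\theta$. So the confined chain is nondecreasing in $u_0$, in $I$, in $\theta$ and in the variables $U_{t,x}$. It only uses the $U_{t,x}$ with $x\in I$, and Harris' inequality applies to increasing events. We will often discard part of the configuration and restart a confined chain from what remains. By monotonicity this gives a lower bound.

\begin{lemma}[One-step mean and variance]\label{lem:one}
Fix $\bar q>0$ and $p\ge2$. If $K$ is fixed or grows slowly enough, there is $\eps_h\to0$ such that, for $0\le y'\le y\le K$ and $0\le q\le\bar q$,
\begin{gather}
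|\E\Ru(y)-y-h^2b(y)|\le\eps_hh^2y,\qquad|\operatorname{Var}\Ru(y)-ha(y)|\le\eps_hhy,\label{eq:mv}\\
\|\Ru(y)-y\|_p^2\le C_ph(1+y),\qquad0\le\E\Ru(y)-\E\Ru(y')\le e^{Ch^2}(y-y'),\label{eq:p}\\
-h^{-1}\log\E e^{-hq\Ru(y)}\le qy+h^2q\bigl(b(y)-\tfrac q2a(y)+\eps_hy\bigr).\label{eq:lap}
\end{gather}
\end{lemma}
\begin{proof}
See Appendix~\ref{app}.
\end{proof}

Iterating~\eqref{eq:p} gives, for any $I$,
\begin{equation}\label{eq:mean}
\E u_t\le e^{Ct}P_tu_0,\qquad\E\kk_t\le e^{Ct}M(u_0)\,\pi_t(I).
\end{equation}
Here $\pi_t(I)$ is the largest probability that the walk with kernel $P$, started in the support of $u_0$, leaves $I$ by time $t$. In the same way, the expected difference in mass between the free and the confined chain is at most $e^{Ct}\E\kk_t$.

\begin{prop}\label{prop:conv}
One can choose $K_h$ so that the following holds. If $h\to0$ and $\theta_h\to\theta$, the interpolated chain started from $u_0$ converges in law in $\mathcal D(\R_+;\Ctem)$ to the solution of~\eqref{eq:spde}. For finite data and $t_h\to t$, the variables $M(u_{t_h})$ and $Z(u_{t_h})$ converge jointly with it.
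\end{prop}
\begin{proof}
We use the following case of \cite[Theorem 2.7]{GCY}. Suppose that random maps $\Ru$ of $[0,1]$ satisfy, uniformly in $y$,
\[
h^{-2}\E[\Ru(y)-y]\to b(y),\quad h^{-1}\E[(\Ru(y)-y)^2]\to a(y),\quad\E|\Ru(y)-y|^{10}=O(h^5),
\]
where $a,b$ are continuous, $b(0)\ge0\ge b(1)$ and $a(0)=a(1)=0$. If the equation with coefficients $a,b$ is unique in law for all continuous data, and the initial data converge in $\Ctem$, then the chain converges to its solution. With Lemma~\ref{lem:one}, this settles case (II).

In case (I), first fix $K>\theta$ and apply the same theorem to $u/K$. The limit is the Wright--Fisher equation with selection and mutation, which is unique in law~\cite{Shi88,KT}. Its noise coefficient is at most $\sqrt{2u}$ and its drift does not depend on $K$. So the usual moment and increment bounds~\cite{Shi94,Tri} are uniform in $K$. Every limit point as $K\to\infty$ solves~\eqref{eq:MT}, and hence these solutions converge. Both limits hold along convergent sequences of parameters and of uniformly bounded data, so they are uniform on compact sets of such pairs. The bounded Lipschitz data form a countable union of such compact sets. A diagonal argument gives $K_h$.

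The last assertion follows from~\eqref{eq:mean}, which bounds the mass far from the origin.
\end{proof}

\section{Proof of Theorem~\ref{thm:contact}}\label{sec:contact}

In this section we assume Theorem~\ref{thm:main} and the standard Lemma~\ref{lem:op} on oriented percolation.

\begin{lemma}\label{lem:sub}
If $\theta<\theta_c$, then $\lambda_c(R)\ge1+\theta/n$ for all large $R$.
\end{lemma}
\begin{proof}
Let $\xi^0$ start from one particle. Let $\xi^H$ start from the product measure of density $1/(Hn)$, where $H\ge1$. By self-duality,
\[
\P(0\in\xi^H_t)=\E\Bigl[1-\bigl(1-\tfrac1{Hn}\bigr)^{|\xi^0_t|}\Bigr]\ge\tfrac12\,\E\min\Bigl(1,\frac{|\xi^0_t|}{Hn}\Bigr).
\]
The branching process bound gives $\E|\xi^0_t|^2\le C_tn$. Since $x\le\min(1,x)+x^2$,
\[
\E|\xi^0_t|\le2Hn\,\P(0\in\xi^H_t)+C_t/H .
\]
By translation invariance, $n\P(0\in\xi^H_t)=\E\int_0^1\rho(\xi^H_t)\,dx$. The branching random walk bound shows that this integral is bounded in $L^2$ as $R\to\infty$. By Chernoff's inequality, $\rho(\xi^H_0)\to1/H$ in $\Ctem$ in probability. Theorems~\ref{thm:MT} and~\ref{thm:main}(b) therefore give
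\[
\limsup_{R\to\infty}\E|\xi^0_t|\le2Ce^{-ct}+C_t/H .
\]
Choose $t$ and then $H$ so that this is less than $1$. By additivity $\E|\xi^0_{kt}|\le(\E|\xi^0_t|)^k$, so the process dies out.
\end{proof}

\begin{lemma}\label{lem:super}
If $\theta>\theta_c$, then $\lambda_c(R)\le1+\theta/n$ for all large $R$.
\end{lemma}
\begin{proof}
Take $\eta,w,C_0$ from Theorem~\ref{thm:main}(d), and put $C_1=2+(\theta+1)C_0$. We choose, in this order, small numbers $\eps$ and $\kappa<\eta w/2$, the comb $G$ given by (d), and a pair $(\ell,T)$ with $\ell$ large.

Say that $\xi$ has a \emph{seed} at the site $y$ if $\rho(\xi\cup\xi')\ge\frac12G(\cdot-y)$ at all sites, for some set $\xi'$ of at most $\kappa n$ particles. For large $R$, a configuration with a seed is nonempty. We claim that the following holds for large $R$, uniformly over all $\xi$ with a seed at $0$.

\emph{With probability at least $1-4\eps$, the process restricted to $[-C_1\ell,C_1\ell]$ has at time $T+1/n$ a seed in each interval $[i\ell,(i+1)\ell]$, $i=-4,\dots,3$.}

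Let $\bar\xi=\xi\cup\xi'$. After discarding particles, we may assume that $\bar\xi$ lies within distance $1$ of the support of $G$, and that each neighborhood contains $O(\sqrt n)$ of its particles. Call a particle of $\bar\xi$ a survivor if its site has no death mark in $[0,1/n]$. Since $e^{-1}>1/3$, Chernoff's inequality shows that the survivors have density at least $G/6$ at all sites, with probability $1-o(1)$.

Condition on such a set of survivors. Independently for each $x\notin\bar\xi$, with probability at least $G(x)/(30n)$, the site $x$ receives an arrow from a survivor and has no death mark in $[0,1/n]$. So at time $1/n$ the process from $\bar\xi$ contains a random set $\beta$ that includes each $x\notin\bar\xi$ independently with probability $G^\circ(x)/n$. The sites of $\bar\xi$ form a fraction $O(1/n)$ of each neighborhood. Hence $\rho(\beta)\to G^\circ$ uniformly, in probability.

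Run the unrestricted process from $\beta$ for time $T$. By Theorems~\ref{thm:MT} and~\ref{thm:main}(d), and the continuity of the limit, the following holds with probability at least $1-\eps-o(1)$. In each of the eight intervals there is a site $y$ such that the density is at least $\frac12G(\cdot-y)$.

Two corrections remain. First, the descendants of $\xi'$ are extinct at time $1$ with probability at least $1-C\kappa$, because one branching particle survives for time $1$ with probability at most $C/n$. On this event, all particles considered above descend from $\xi$. Second, consider the particles that descend from $\beta$ along a path leaving $[-C_1\ell,C_1\ell]$. Their expected number is at most
\[
C_G\,n\,e^{\theta T}\,e^{T-(C_1-1)\ell}\le C_G\,n\,e^{-\ell},
\]
by the branching random walk bound and Doob's inequality for the exponential of the walk. Choose $\kappa$ with $C\kappa\le\eps$, and $\ell$ with $C_Ge^{-\ell}\le\kappa\eps$. Then with probability at least $1-\eps$ there are at most $\kappa n$ such particles. They serve as the new set $\xi'$, and the claim follows.

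Call $(z,m)$ wet if there is a seed in $2\ell z+[-\ell,\ell]$ at time $m(T+1/n)$. By the claim, a wet site makes both $(z\pm1,m+1)$ wet with conditional probability at least $1-4\eps$. The range of dependence is determined by $C_1$, which was fixed before $\eps$. For small $\eps$, Lemma~\ref{lem:op} shows that a finite configuration survives with positive probability. By additivity, so does a single particle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contact}]
Combine Lemmas~\ref{lem:sub} and~\ref{lem:super}, and recall that $n=R^{2/3}$.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{Concave functionals of the chain}
Call a continuous function $\Psi$ of finitely supported configurations \emph{admissible} if it is nondecreasing, $\Psi(0)=0$, and
\[
\Psi(u+v+v')-\Psi(u+v)\le\Psi(u+v')-\Psi(u)\qquad\text{whenever }u,v,v'\ge0,\ u+v+v'\le K .
\]
The inequality says that $\Psi$ is concave in each coordinate and submodular in each pair of coordinates. Examples are $u(x)$, $M$, $\min(1,M)$ and $\min(1,Z/k)$. An admissible $\Psi$ is subadditive, and
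\begin{equation}\label{eq:lip}
\Psi\le\Lambda M\quad\Longrightarrow\quad0\le\Psi(u+v)-\Psi(u)\le\Lambda M(v).
\end{equation}

\begin{lemma}\label{lem:cone}
If $\Psi$ is admissible, so is $\Psi_t(u)=\E_u\Psi(u_t)$, where $u_t$ is the free chain. If also $\Psi\le\min(1,M)$, then $\Psi_t\le CM$, with $C$ independent of $t$ and $\Psi$.
\end{lemma}
\begin{proof}
We first check that the semigroup of~\eqref{eq:Y} preserves nondecreasing concave functions. For the diffusion without drift this is Hobson's theorem~\cite[Theorem 3.1]{Hob}. The flow of $\dot y=b(y)$ is increasing and concave in the initial value, because its Euler steps are. Trotter's product formula combines the two, since $\mathcal C^2[0,K]$ is a core for the generator~\cite{Eth}.

Now apply $\Ru$ to one coordinate of an admissible function. Concavity in that coordinate is preserved by the first step. An increment in another coordinate is a nonincreasing function of the updated one, and it stays so because $\Ru$ is stochastically monotone. The inequalities involving only other coordinates are preserved by averaging. Finally, composition with the positive linear map $P$ preserves admissibility. This proves the first assertion.

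By~\eqref{eq:lap} with $q=\gamma$ and~\eqref{eq:H}, the process $1-e^{-\gamma M(u_t)}$ is a supermartingale. Since $\min(1,M)\le2(1-e^{-\gamma M})$, we get $\Psi_t\le2\gamma M$.
\end{proof}

\subsection{The total mass of the limiting equation}

\begin{lemma}\label{lem:dich}
Let $u$ solve~\eqref{eq:spde} with finite data. Then $M_t\to0$ or $M_t\to\infty$ almost surely. On the second event, $Z(u_t)\to\infty$ in probability.
\end{lemma}
\begin{proof}
By It\^o's formula and the last inequality in~\eqref{eq:H}, which also holds for the coefficients of~\eqref{eq:MT}, $e^{-\gamma M_t}$ is a bounded submartingale with drift at least $cM_te^{-\gamma M_t}$. It converges and its drift is integrable in time. This gives the dichotomy.

In case (II) we have $Z=M$. In case (I), call a cell heavy if its mass at time $t$ is at least $1$. Choose a smooth function $\zeta:\R\to[0,1]$ that equals $1$ on the heavy cells, vanishes at distance at least $1$ from them, and has $|\zeta'|,|\zeta''|\le C$. For $s\in[0,1]$ put $\psi_s=1-(1-s)\zeta$ and $\phi_s=\psi_s^4$. Then $(\partial_s+\frac16\partial_x^2)\phi_s$ is at most $C\psi_s^2$ and vanishes off the support of $\zeta$. Since $Cu\psi^2-u^2\psi^4\le C^2/4$,
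\[
\frac d{ds}\E[\langle u_{t+s},\phi_s\rangle\mid\F_t]\le\theta\,\E[\langle u_{t+s},\phi_s\rangle\mid\F_t]+CZ(u_t).
\]
Also $\langle u_t,\phi_0\rangle\le Z(u_t)$ and $\phi_1=1$. So $\E[M_{t+1}\mid\F_t]\le CZ(u_t)$, and therefore $\P(Z(u_t)\le k,\,M_{t+1}>k')\le Ck/k'$. Let $t\to\infty$ and then $k'\to\infty$.
\end{proof}

In particular $V_\theta(u_0)=\lim_{t\to\infty}\E\min(1,M_t)$. By Proposition~\ref{prop:conv}, it is nondecreasing in $u_0$ and in $\theta$.

\subsection{Oriented percolation}
The next lemma combines the domination theorem of~\cite{LSS}, applied level by level, with standard properties of oriented percolation with parameter close to $1$~\cite{Dur}.

\begin{lemma}\label{lem:op}
For each $k$ there is $\eps_k>0$ with the following property. Let $W_m\subset\{z\in\Z:z+m\text{ even}\}$ be adapted random sets, and let $W_0$ be finite and nonempty. Suppose that for each $z\in W_m$ there is an event on which $z\pm1\in W_{m+1}$. Suppose that, given the past up to level $m$, these events are $k$-dependent and have probability at least $1-\eps_k$. Then $W$ dominates an independent oriented site percolation started from $W_0$, for which:
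\begin{itemize}
\item[(i)] the survival probability is at least $1/2$, and it tends to $1$ as $|W_0|\to\infty$;
\item[(ii)] on survival, for each open interval $J\subset[-\frac12,\frac12]$, the number of wet sites in $mJ$ at level $m$ tends to infinity in probability.
\end{itemize}
\end{lemma}

\section{Moment bounds and creation of combs}\label{sec:moments}

In this section $u$ is the chain confined to an interval $I\supset[-3,4]$, possibly $I=\R$.

\begin{lemma}\label{lem:mom}
For $t\le1$,
\begin{equation}\label{eq:L2}
\E\langle u_t^2,1\rangle\le C\langle(P_tu_0)^2,1\rangle+C\sqrt t\,M(u_0).
\end{equation}
There is a function $\omega$ with $\omega(t)\to0$ as $t\to0$ such that, if $0\le u_0\le\1_{[-1,2]}$, then
\begin{equation}\label{eq:sup}
\E\sup_{x\in[-2,3]}\bigl(P_tu_0(x)-u_t(x)\bigr)_+\le\omega(t).
\end{equation}
\end{lemma}
\begin{proof}
See Appendix~\ref{app}.
\end{proof}

The next proposition shows that a small mass $m$ is mostly carried by an event of probability of order $m$, on which it has become macroscopic.

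\begin{prop}\label{prop:cluster}
There are $t_0,\delta\in(0,1)$ with the following property. Let $u_0$ be supported in $[0,1]$ with mass $m\le t_0$, and put $N=\langle\min(u_{t_0},1),\1_{[-1,2]}\rangle$. Then
\[
\E\bigl[M(u_{t_0})-N\1_{\{N\ge\delta\}}\bigr]\le\frac m4,\qquad\frac m8\le\P(N\ge\delta)\le\frac{2m}\delta .
\]
\end{prop}
\begin{proof}
Take $t_0$ small and $\delta=t_0^{5/4}$. Since $\langle(P_su_0)^2,1\rangle\le Cm^2(s+h^2)^{-1/2}$ and $m\le t_0$, the bound~\eqref{eq:L2} gives
\begin{equation}\label{eq:q}
\E\langle u_{t_0}^2,1\rangle\le Cm\,t_0^{1/2},\qquad h^2\sum_{s<t_0}\E\langle u_s^2,1\rangle\le Cm\,t_0^{3/2}.
\end{equation}
Let $c$ be the constant in the lower bound for $a$ in~\eqref{eq:H}, and put $q_s=(\delta+\frac c8(t_0-s))^{-1}$. Then $q_{s+h^2}-q_s\le\frac c8h^2q_{s+h^2}^2$, and $q_s$ is large when $t_0$ is small. Apply~\eqref{eq:lap} with $q=q_{s+h^2}$ in every colony, and use~\eqref{eq:H}. This gives
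\[
-\log\E\bigl[e^{-q_{s+h^2}M(u_{s+h^2})}\mid\F_s\bigr]\le q_sM(u_s)+Ch^2\delta^{-2}\langle u_s^2,1\rangle .
\]
Summing over $s$ and using~\eqref{eq:q}, we get $\E[1-e^{-M(u_{t_0})/\delta}]\le q_0m+C\delta^{-2}mt_0^{3/2}$. Hence
\[
\E\min(M(u_{t_0}),\delta)\le Cm\bigl(\delta/t_0+t_0^{3/2}/\delta\bigr)\le Cm\,t_0^{1/4}.
\]
Moreover,
\[
M(u_{t_0})-N\1_{\{N\ge\delta\}}\le\langle u_{t_0},\1_{[-1,2]^c}\rangle+\langle u_{t_0}^2,1\rangle+\min(M(u_{t_0}),\delta).
\]
By~\eqref{eq:mean} and~\eqref{eq:q}, the right side has mean at most $m/4$ for small $t_0$.

By~\eqref{eq:H}, \eqref{eq:mv}, \eqref{eq:mean} and~\eqref{eq:q}, we also have $\frac34m\le\E M(u_{t_0})\le2m$ for small $t_0$. So $\E[N;N\ge\delta]\ge m/2$. The lower bound on $\P(N\ge\delta)$ follows from $N\le4$. The upper bound is Markov's inequality.
\end{proof}

\begin{prop}\label{prop:comb}
There are $\eta,w\in(0,1)$ and $D_0>0$ with the following property. For each comb $G$ of height $\eta$, half-width $w$ and spacing in $D_0\N$, there are $c_G,\tau_G>0$ and $r_G\in\N$ such that the chain confined to $[-r_G,r_G]$ satisfies, for every $u_0$,
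\[
\P\bigl(u_{\tau_G}\text{ contains $G$ at some point of }[-4,4]\bigr)\ge c_G\min(1,m_0(u_0)).
\]
\end{prop}
\begin{proof}
\emph{One bump.} Let $m=m_0(u_0)$. Keep a part of $u_0$ that is supported in $[0,1]$ and has mass $\min(m,t_0)$, and confine the chain to $[-3,4]$. By Proposition~\ref{prop:cluster}, with probability at least $c\min(1,m)$ we can restart at time $t_0$ from some $v\le\1_{[-1,2]}$ with mass at least $\delta$.

Choose $t_1$ so small that $\omega(t_1)\le\delta/80$ and that $P_{t_1}v$ has mass at least $\delta/2$ in $[-2,3]$. The Lipschitz constant of $P_{t_1}v$ is at most $Ct_1^{-1/2}$. So there is $w>0$, independent of $v$, such that $P_{t_1}v\ge\delta/20$ on some interval of length $4w$ in $[-2,3]$. Put $\eta=\delta/40$ and $t_2=t_0+t_1$. By~\eqref{eq:sup}, we conclude that with probability at least $c\min(1,m)$,
\begin{equation}\label{eq:bump}
u_{t_2}\ge\eta\ \text{ on some interval of length $4w$ in }[-2,3].
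\end{equation}

\emph{Many bumps.} Let $\beta=\eta\1_{[-w,w]}$. An interval of length $4w$ contains the supports of two distinct translates of $\beta$ by multiples of $w$. Apply~\eqref{eq:bump} to $u_0=\beta$. By the pigeonhole principle, there is $d\in w\Z$ with $0<|d|\le3$ such that the chain confined to $[-4,4]$ contains $\beta$ at $d$ at time $t_2$ with probability at least some $c'>0$. By symmetry the same holds for $-d$.

The number $d$ may depend on $h$ and $\theta$, but it takes finitely many values. Let $D_0$ be a common multiple of the numbers $2|d|$. For a comb $G$ with spacing in $D_0\N$, choose an even $k$ so large that the center of each tooth can be reached by exactly $k$ steps $\pm d$. Starting from $\beta$, the chain confined to $[-4k,4k]$ then covers any given tooth at time $kt_2$ with probability at least $(c')^k$. By Harris' inequality, it covers all teeth with probability bounded below. Together with~\eqref{eq:bump}, this proves the proposition with $\tau_G=(k+1)t_2$.
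\end{proof}

From now on, all combs are of the kind given by Proposition~\ref{prop:comb}. Attempts to create a comb from cells at distance more than $2r_G$ use disjoint sets of the variables $U_{t,x}$. They are therefore conditionally independent given the starting configuration.

\section{Exponential decay}\label{sec:decay}

Let $\theta<\theta'$, and write $\E$ and $\E'$ for the corresponding free chains. The first lemma says that the larger mean at $\theta'$ pays for the variance.

\begin{lemma}\label{lem:trade}
There is $c_1>0$ such that, with $\eps_0=c_1(\theta'-\theta)$, every admissible $\Psi\le\eps_0M$ satisfies
\[
\E'_u\exp\bigl(-\Psi(u_{h^2})\bigr)\le\exp\bigl(-\E_u\Psi(u_{h^2})\bigr).
\]
\end{lemma}
\begin{proof}
Consider first one colony. Let $\varphi$ be smooth on $[0,K]$ with $0\le\varphi'\le\eps_0h$. Let $\varphi_s(y)=\E_y\varphi(Y_s)$, where $Y$ solves~\eqref{eq:Y} with parameter $\theta$. This function is twice continuously differentiable up to the boundary~\cite{Eth}. By the comparison theorem and the concavity of $b$, we have $0\le\varphi_s'\le2\eps_0h$ for $s\le h^2$. If $Y'$ solves~\eqref{eq:Y} with parameter $\theta'$, then the drift of $\exp(-\varphi_{h^2-s}(Y'_s))$ is
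\[
e^{-\varphi_{h^2-s}(Y'_s)}\,\varphi'_{h^2-s}(Y'_s)\Bigl[-(\theta'-\theta)Y'_s+\frac{a(Y'_s)}{2h}\,\varphi'_{h^2-s}(Y'_s)\Bigr].
\]
Since $a(y)\le Cy$, this is nonpositive for small $c_1$. Hence
\[
\E'e^{-\varphi(\Ru(y))}\le e^{-\E\varphi(\Ru(y))}.
\]
By approximation, the same holds for every nondecreasing $\varphi$ with Lipschitz constant at most $\eps_0h$.

By~\eqref{eq:lip}, $\Psi$ is such a function of each coordinate, and it remains so after averaging over other coordinates. The colonies are updated independently, and only finitely many are nonzero. Apply the one-colony inequality to each of them in turn.
\end{proof}

\begin{prop}\label{prop:decay}
There is $c_2>0$ such that, if $\theta<\theta'$ and $V_{\theta'}(u^*)\le c_2(\theta'-\theta)$, then the bounds of Theorem~\ref{thm:main}(b) hold at $\theta$.
\end{prop}
\begin{proof}
For the chain at $\theta$, put
\[
\Psi_t(u)=\E_uM(u_t),\qquad\Lambda(t)=\sup_{u\ne0}\Psi_t(u)/M(u)\le e^{Ct}.
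\]
By Lemma~\ref{lem:cone}, $\Psi_t$ is admissible. By subadditivity and translation invariance, the supremum may be restricted to data supported in $[0,1]$ with mass at most $t_0$. For such data, \eqref{eq:lip} gives, in the notation of Proposition~\ref{prop:cluster},
\[
\Psi_s(u_{t_0})\le\Lambda(s)\bigl[M(u_{t_0})-N\1_{\{N\ge\delta\}}\bigr]+\Psi_s(u^*)\1_{\{N\ge\delta\}}.
\]
Taking expectations, we get
\begin{equation}\label{eq:rec}
\Lambda(s+t_0)\le\tfrac14\Lambda(s)+2\delta^{-1}\Psi_s(u^*).
\end{equation}

For the limiting equation at $\theta'$ started from $u^*$, Lemma~\ref{lem:dich} shows that $\E'e^{-\eps_0M_t}\to1-V_{\theta'}(u^*)$. If $c_2$ is small, Proposition~\ref{prop:conv} therefore gives a time $t_*$ such that, for all small $h$,
\[
\E'_{u^*}\exp\bigl(-\eps_0M(u_{t_*})\bigr)\ge e^{-\delta\eps_0/8}.
\]
Fix $s\ge0$ and let $\Lambda^*=\max_{[s,s+t_*]}\Lambda$. Lemma~\ref{lem:trade} applies to $\eps_0\Psi_r/\Lambda^*$ for each $r\in[s,s+t_*]$. Iterating it,
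\[
\exp\bigl(-\eps_0\Psi_{s+t_*}(u^*)/\Lambda^*\bigr)\ge\E'_{u^*}\exp\bigl(-\eps_0\Psi_s(u_{t_*})/\Lambda^*\bigr)\ge e^{-\delta\eps_0/8}.
\]
So $\Psi_{s+t_*}(u^*)\le\delta\Lambda^*/8$, and~\eqref{eq:rec} yields
\[
\Lambda(s+t_*+t_0)\le\tfrac12\max_{[s,s+t_*]}\Lambda\qquad\text{for all }s\ge0 .
\]
Hence $\Lambda(t)\le Ce^{-ct}$, uniformly in small $h$.

If $u_0\le H$, subadditivity and translation invariance give
\[
\E_{u_0}u_t(x)\le\sum_y\E_{H\1_{\{y\}}}u_t(x)=h^{-1}\Psi_t(H\1_{\{0\}})\le\Lambda(t)H .
\]
Both bounds pass to the limit by Proposition~\ref{prop:conv} and Fatou's lemma.
\end{proof}

\section{Block construction}\label{sec:block}

Let $\Sigma$ be the set of $\theta\in\Theta$ such that $V_\theta(u_0)>0$ for some finite datum.

\begin{lemma}\label{lem:bigcomb}
If $\theta\in\Sigma$ and $\eps>0$, there is a comb $G$ with $V_\theta(G^\circ)\ge1-\eps$.
\end{lemma}
\begin{proof}
Let $\beta^\circ$ be the central tooth of $G^\circ$. Any finite datum is bounded by a finite sum of translates of $\beta^\circ$. Subadditivity of $\E_u\min(1,M(u_t))$ passes to the limit and gives $V:=V_\theta(\beta^\circ)>0$.

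Let $\eps'=\eps/4$. By Lemma~\ref{lem:dich} there is $s$ such that the solution from $\beta^\circ$ satisfies
\[
\P(M_s>1)\ge V/2,\qquad\E[1-\min(1,M_t);M_s\ge1]\le\eps'V/8\quad\text{for all }t\ge s .
\]
Fix $t\ge s$, and put $\Psi(u)=\E_u\min(1,M(u_{t-s}))$ for the free chain. By Proposition~\ref{prop:conv} and Markov's inequality, the chain from $\beta^\circ$ satisfies $\P(\Psi(u_s)\ge1-\eps')\ge V/3$ for small $h$.

By Lemma~\ref{lem:cone} and~\eqref{eq:lip}, $\Psi$ has a Lipschitz constant that does not depend on $t$. So by~\eqref{eq:mean} there is $D\in D_0\N$, independent of $t$, such that the chain confined to $(-D/2,D/2)$ satisfies $\P(\Psi(u_s)\ge1-2\eps')\ge V/4$.

If $G$ has $k$ teeth with spacing $D$, the chain from $G^\circ$ dominates $k$ independent translates of this confined chain. Hence
\[
\E_{G^\circ}\min(1,M(u_t))\ge(1-2\eps')\bigl(1-(1-V/4)^k\bigr)\ge1-\eps
\]
for a suitable $k$ that does not depend on $t$. Let $h\to0$ and then $t\to\infty$.
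\end{proof}

Let $\ell$ be a large even integer. Start the free chain $u$, and the chain $\tilde u$ confined to $[-2\ell,2\ell]$, from a comb supported in $[-\ell,\ell]$. Let $S$ be the set of cells contained in $\{3\ell/2\le|x|\le2\ell\}$, and define the occupation of the sides by
\[
O_t=h^2\sum_{s<t}\sum_{j\in S}\min(1,m_j(\tilde u_s)).
\]
The next lemma says that confinement costs little while this occupation is bounded. Its error term does not depend on $t$.

\begin{lemma}\label{lem:confine}
For all $k,k'\ge1$ and $t\ge0$,
\[
\P\bigl(O_t<k,\ Z(\tilde u_t)\le k'\bigr)\le2\,\E\Bigl[1-\min\Bigl(1,\frac{Z(u_t)}{2k'}\Bigr)\Bigr]+\frac{Ck}\ell .
\]
\end{lemma}
\begin{proof}
Let $\tau$ be the minimum of $t$ and the first time at which $O\ge k$. Then $O_\tau\le2k$ for small $h$. For an integer $j$, let $Z^{(j)}$ be the sum of $\min(1,m_i)$ over the six cells that meet a small neighborhood of $\{j\le|x|\le j+1\}$. By the pigeonhole principle there is $j\in[3\ell/2+1,2\ell-2]$ with
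\begin{equation}\label{eq:pigeon}
\E\,h^2\sum_{s<\tau}Z^{(j)}(\tilde u_s)\le Ck/\ell .
\end{equation}

\emph{Step 1: little mass is removed.} Let $\chi(x)=\chi_0(|x|-j)$, where $\chi_0$ is smooth and increases from $0$ on $(-\infty,0]$ to $1$ on $[1,\infty)$. Put $\phi=\gamma\chi^4$ and $X_s=\langle\tilde u_s,\phi\rangle+\gamma\kk_s$. Then $X_0=0$. Let $v=\1_{[-2\ell,2\ell]}P\tilde u_s$. Since $\phi=\gamma$ outside $[-2\ell,2\ell]$, \eqref{eq:lap} gives
\[
-\log\E[e^{-X_{s+h^2}}\mid\F_s]-X_s\le h^2\Bigl\langle\tilde u_s\frac{P\phi-\phi}{h^2}+\phi\bigl(b(v)-\tfrac\phi2a(v)+\eps_hv\bigr),\,1\Bigr\rangle .
\]
Where $\phi$ is constant on the three neighboring sites, the summand is nonpositive by~\eqref{eq:H}. At the other sites, $h^{-2}(P\phi-\phi)\le C(\chi^2+h^2)$ and $\tilde u_s\le\frac32v$. So the summand is at most
\[
Cv(\chi^2+h^2)-\gamma\chi^4v^2\le C\min(v,1),
\]
where we used $h^2K\le1$. The right side of the previous display is therefore at most $Ch^2Z^{(j)}(\tilde u_s)$. It follows that
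\[
1-e^{-X_s}-Ch^2\sum_{r<s}Z^{(j)}(\tilde u_r)
\]
is a supermartingale. With~\eqref{eq:pigeon}, we obtain
\begin{equation}\label{eq:killed}
\E\min(1,\kk_\tau)\le Ck/\ell .
\end{equation}

\emph{Step 2: comparison with the free chain.} Let $\Psi_r(u)=\E_u\min(1,Z(u_r)/(2k'))$. By Lemma~\ref{lem:cone} and~\eqref{eq:lip}, removing a mass $\Delta$ lowers $\Psi_r$ by at most $\min(1,C\Delta)$, uniformly in $r$. By~\eqref{eq:p}, the same is true if the mass is removed just before an update. Hence
\[
\Psi_{t-s}(\tilde u_s)+\sum_{r<s}\min\bigl(1,C(\kk_{r+h^2}-\kk_r)\bigr),\qquad s\le t,
\]
is a submartingale. Stop it at $\tau$ or when $\kk$ first reaches $1$, whichever comes first. At that time the sum is at most $C\min(1,\kk_\tau)$. On the event
\[
\mathcal E=\{O_t<k,\ Z(\tilde u_t)\le k',\ \kk_t<1\},
\]
the stopping time is $t$ and the first term is at most $1/2$. Therefore
\[
\tfrac12\P(\mathcal E)\le1-\Psi_t(u_0)+C\,\E\min(1,\kk_\tau).
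\]
Finally, $\P(O_t<k,\kk_t\ge1)\le\E\min(1,\kk_\tau)$. Now use~\eqref{eq:killed}.
\end{proof}

For the chain started from a comb $G$ and confined to $[-3\ell,3\ell]$, define the increasing events
\begin{align*}
A^\pm_t&=\{\text{at some time $s\le t$ it contains $G$ at a point of }\pm[\ell,3\ell]\},\\
B^\pm_t&=\{\text{at time $t$ it contains $G$ at a point of }\pm[0,3\ell]\}.
\end{align*}

\begin{prop}\label{prop:moves}
Let $\theta\in\Sigma$ and $\eps\in(0,1/4)$. There are $G$, $\ell$ and $T_{\max}$ with the following property. For all $\theta'$ close to $\theta$ and all small $h$, there is $T\in[1,T_{\max}]$ such that the chain at $\theta'$ satisfies
\[
\P(A^\pm_T)\ge1-\eps,\qquad\P(B^\pm_t)\ge1-\eps\quad\text{for all }t\in[T/2,T).
\]
\end{prop}
\begin{proof}
Choose $G$ with $V_\theta(G^\circ)\ge1-\eps^4/6$. We will take $\ell$ so large that $G$ is supported in $[-\ell,\ell]$ and $\ell\ge2r_G+10$. The chain confined to $[-3\ell,3\ell]$ dominates $\tilde u$, and it dominates every attempt to create $G$ from a cell of $\tilde u$.

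\emph{Many attempts.} Suppose that $Z(\tilde u_t)\ge k$. Some residue class of cells modulo $2r_G+1$ contributes at least $k/(2r_G+1)$ to this sum. The attempts from these cells are conditionally independent. By Proposition~\ref{prop:comb}, for some $c>0$ depending on $G$,
\begin{equation}\label{eq:top}
\P\bigl(Z(\tilde u_t)\ge k,\ \text{neither of }B^\pm_{t+\tau_G}\bigr)\le e^{-ck}.
\end{equation}

For the sides, fix a residue class of cells modulo $2r_G+1$ and a residue class of times modulo $\tau_G$. Let $O'$ be the sum of $\min(1,m_j(\tilde u_s))$ over $j\in S$ and $s<t$ in these classes. The attempts from these pairs $(j,s)$ use disjoint variables. Conditioning successively on the past gives
\[
\E\bigl[e^{c_GO'};\ \text{neither of }A^\pm_{t+\tau_G}\bigr]\le1 .
\]
The average of $O'$ over all pairs of classes is $O_t/(\tau_G(2r_G+1))$. By Jensen's and Markov's inequalities,
\begin{equation}\label{eq:side}
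\P\bigl(O_t\ge k,\ \text{neither of }A^\pm_{t+\tau_G}\bigr)\le e^{-ck}.
\end{equation}

\emph{Choice of scales.} We make the following choices in order.
\begin{itemize}
\item[1.] Choose $k$ with $2e^{-ck}\le\eps^4/4$.
\item[2.] By Lemma~\ref{lem:dich}, choose $T_0\ge1$ such that the solution of~\eqref{eq:spde} from $G^\circ$ satisfies $\E[1-\min(1,Z(u_t)/(2k))]\le\eps^4/5$ for all $t\ge T_0$. Put $T_1=T_0+\tau_G$.
\item[3.] Choose $\ell$ so large that the term $Ck/\ell$ in Lemma~\ref{lem:confine} is at most $\eps^4/4$, and that $\P(A^+_{2T_1})\le1/2$. The second condition holds for large $\ell$ because $e^{-Ct}\langle u_t,\cosh\rangle$ is a supermartingale for the chain.
\item[4.] Put $k'=4\ell+2$, so that $Z(\tilde u_t)\le k'$ always. Choose $T_2\ge T_0$ such that the solution from $G^\circ$ satisfies $\E[1-\min(1,Z(u_{T_2})/(2k'))]\le\eps^4/5$. Put $T_{\max}=T_2+\tau_G$.
\end{itemize}
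By Proposition~\ref{prop:conv} and monotonicity, the bound in~2 for $t\in[T_0,T_2]$ and the bound in~4 hold, with $\eps^4/4$ in place of $\eps^4/5$, for the chain started from $G$. This is true for all $\theta'$ close to $\theta$ and all small $h$.

\emph{Conclusion.} By Lemma~\ref{lem:confine}, \eqref{eq:top} and~\eqref{eq:side}, for $t\in[T_1,T_{\max}]$ the probability that none of the four events $A^\pm_t,B^\pm_t$ occurs is at most $\eps^4$. Harris' inequality and reflection symmetry give
\begin{equation}\label{eq:sqrt}
\bigl(1-\P(A^+_t)\bigr)\bigl(1-\P(B^+_t)\bigr)\le\eps^2,\qquad t\in[T_1,T_{\max}].
\end{equation}
In the same way, choice~4 shows that the probability that neither of $A^\pm_{T_{\max}}$ occurs is at most $\eps^4$. So $\P(A^+_{T_{\max}})\ge1-\eps$.

Let $T$ be the first time at which $\P(A^+_T)\ge1-\eps$. Then $2T_1\le T\le T_{\max}$. For $t\in[T/2,T)$ the first factor in~\eqref{eq:sqrt} exceeds $\eps$, so the second is at most $\eps$.
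\end{proof}

\begin{prop}\label{prop:perc}
Let $\theta\in\Sigma$. There are $G_1$, $\ell$ and $T_{\max}$ such that, for all $\theta'$ close to $\theta$ and all small $h$, there is $T\in[1,T_{\max}]$ for which the sets
\[
W_m=\bigl\{z:\ z+m\text{ even},\ u_{8Tm}\text{ contains $G_1$ at a point of }6\ell z+[-3\ell,3\ell]\bigr\}
\]
satisfy the hypotheses of Lemma~\ref{lem:op} whenever $W_0$ is finite and nonempty.
\end{prop}
\begin{proof}
Apply Proposition~\ref{prop:moves} with $44\eps\le\eps_4$, and call the resulting comb $G_1$. Restarting from one copy of $G_1$, we can make either of two moves in a chosen direction, each with probability at least $1-\eps$. A side move displaces the comb by a distance in $[\ell,3\ell]$ and ends at a stopping time not later than $T$. A top move displaces it by at most $3\ell$ and has any prescribed duration in $[T/2,T)$.

Start from a comb at a point of $[-3\ell,3\ell]$. Make side moves to the right until the position is at least $3\ell$. This takes at most six moves and ends in $[3\ell,6\ell]$. The time that remains until $8T$ lies in $[2T,8T]$. Split it into at most sixteen durations in $[T/2,T)$, and make top moves directed towards $6\ell$. The position stays in $[3\ell,9\ell]$.

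Together with its mirror image, this strategy succeeds with probability at least $1-44\eps$. It only uses variables $U_{t,x}$ with $|x|\le12\ell$. The corresponding events for different $z$ are therefore conditionally $4$-dependent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\theta_c=\inf\Sigma$, or $\theta_c=\sup\Theta$ if $\Sigma$ is empty. By monotonicity, every $\theta\in\Theta$ with $\theta>\theta_c$ belongs to $\Sigma$. For $\theta\le0$ the mass is a nonnegative supermartingale, so $\theta_c\ge0$.

\emph{(a)} The dichotomy is Lemma~\ref{lem:dich}. Let $\theta\in\Sigma$, let $\theta'$ be close to $\theta$, and let $u_0$ be any finite datum. By Proposition~\ref{prop:comb}, the chain at $\theta'$ creates $G_1$ with probability at least some $c>0$ that does not depend on $h$. By Proposition~\ref{prop:perc} and Lemma~\ref{lem:op}(i),
\[
\P\bigl(M(u_{\tau_{G_1}+8Tm})\ge\eta w\bigr)\ge c/2\qquad\text{for all }m .
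\]
Let $h\to0$ along a subsequence on which $T$ converges. The solution at $\theta'$ then satisfies $\P(M_t\ge\eta w)\ge c/2$ along a sequence of times tending to infinity. By Lemma~\ref{lem:dich}, $V_{\theta'}(u_0)>0$. So $\Sigma$ is open and $\theta_c\notin\Sigma$, and for $\theta\in\Sigma$ every finite datum survives with positive probability.

By the proof of Lemma~\ref{lem:dich}, $V_\theta(u_0)\le\E[1-e^{-\gamma M_t}]$ for every $t$. The right side is continuous in $\theta$ by Proposition~\ref{prop:conv}. At $\theta_c$ it tends to $0$ as $t\to\infty$. Hence $V_\theta(u_0)\to0$ as $\theta\downarrow\theta_c$.

\emph{(b)} Apply Proposition~\ref{prop:decay} with any $\theta'\in(\theta,\theta_c)$.

\emph{(c)} If $\theta_c<\theta<\theta'$, there is no exponential decay at $\theta$. So Proposition~\ref{prop:decay} gives $V_{\theta'}(u^*)>c_2(\theta'-\theta)$. Let $\theta\downarrow\theta_c$.

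\emph{(d)} Take $G_1,\ell,T_{\max}$ from Proposition~\ref{prop:perc}, and put $C_0=12T_{\max}/\ell$. Given $\eps$, let $G$ be a comb with many teeth, whose spacing is a large common multiple of $D_0$ and $12\ell$. Start the chain from $G^\circ$. The teeth make independent attempts to create $G_1$, each with success probability bounded below. So at time $\tau_{G_1}$ the set $W_0$ is large with high probability. By Lemma~\ref{lem:op}(i), we can fix $G$ so that the dominated percolation survives with probability at least $1-\eps/2$.

For large $m$ put
\[
\ell'=\tfrac34\ell m,\qquad T'=\tau_{G_1}+8Tm+\tau_G\le C_0\ell' .
\]
By Lemma~\ref{lem:op}(ii), on survival the number of copies of $G_1$ at level $m$ in the middle half of $[i\ell',(i+1)\ell']$ tends to infinity in probability, for each $i=-4,\dots,3$. Each copy provides a cell of mass at least $\eta w/2$. We use a well separated subfamily of these cells for independent attempts to create $G$. For all large $m$, uniformly in small $h$, the chain at time $T'$ then contains $G$ at a point of each of the eight intervals with probability at least $1-\eps$.

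This is a closed event in $\Ctem$. Let $h\to0$ along a subsequence on which $T$ converges. Proposition~\ref{prop:conv} gives (d) with the pair $(\ell',T')$.
\end{proof}

\appendix
\section{Appendix}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:one}]
Let $Y,Y'$ solve~\eqref{eq:Y} from $y\ge y'$ with the same Brownian motion. Then $Y\ge Y'$ and $b(Y)-b(Y')\le\theta(Y-Y')$. This gives the second part of~\eqref{eq:p}, and in particular $\E Y_s\le e^{Cs}y$.

Let $\mathcal A$ be the generator of $Y$. For $f\in\{a,b\}$ we have $|\mathcal Af(y)|\le C_Ky/h$. Hence $|\E f(Y_s)-f(y)|\le C_Khy$ for $s\le h^2$. Insert this into
\[
\E\Ru(y)-y=\int_0^{h^2}\E b(Y_s)\,ds,\qquad\E(\Ru(y)-y)^2=\int_0^{h^2}\E\Bigl[\frac{a(Y_s)}h+2(Y_s-y)b(Y_s)\Bigr]ds .
\]
We obtain~\eqref{eq:mv} with $\eps_h=C_Kh$. This tends to $0$ if $K$ grows slowly enough.

Next, $\mathcal A(1+y)^p\le C_ph^{-1}(1+y)^p$, so $\|Y_s\|_p\le C_p(1+y)$ for $s\le h^2$. The Burkholder--Davis--Gundy inequality bounds the squared $L^p$ norm of the martingale part by $C_ph(1+y)$. The drift part is at most $C_Kh^2\le\sqrt h$. This proves the first part of~\eqref{eq:p}.

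Finally, $X=hq(\Ru(y)-\E\Ru(y))$ is centered and bounded by $h\bar qK=o(1)$. So $\log\E e^{-X}\ge\frac12(1-o(1))\E X^2$. Together with~\eqref{eq:mv}, this gives~\eqref{eq:lap} after enlarging $\eps_h$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mom}]
Let $p_k$ be the $k$-step kernel of $P$ in lattice units. We use the standard bounds, see~\cite[Section 5.2]{GCY},
\[
p_k(z)\le\frac C{\sqrt{k+1}},\qquad\sum_z\bigl(p_k(z)-p_k(z+y)\bigr)^2\le C\min\Bigl(\frac1{\sqrt{k+1}},\frac{|y|}{k+1}\Bigr).
\]
Also $p_k(z)\le1/|z|$, because $p_k$ is symmetric and unimodal.

Put $v_s=\1_IPu_s$ and $\zeta_s=u_{s+h^2}-\E[u_{s+h^2}\mid\F_s]$. Given $\F_s$, the variables $\zeta_s(x)$ are independent and centered, with variance at most $Chv_s(x)$. Iterating $u_{s+h^2}\le e^{Ch^2}Pu_s+\zeta_s$ gives
\begin{equation}\label{eq:mild}
0\le u_t\le e^{Ct}P_tu_0+\sum_{s<t}e^{C(t-s-h^2)}P_{t-s-h^2}\zeta_s .
\end{equation}
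By orthogonality and~\eqref{eq:mean}, the expected squared $L^2$ norm of the sum is at most
\[
ChM(u_0)\sum_{k<t/h^2}(k+1)^{-1/2}\le C\sqrt t\,M(u_0).
\]
This proves~\eqref{eq:L2}.

Now let $u_0\le\1_{[-1,2]}$. Fix $p=10$ and put $S_p=\sup_{s\le1,\,x}\|u_s(x)\|_p$, which is at most $K$. By~\eqref{eq:p}, $\|\zeta_s(x)\|_p^2\le Ch(1+S_p)$. Burkholder's inequality in~\eqref{eq:mild} gives $S_p\le C+C\sqrt{1+S_p}$, so $S_p\le C$.

By~\eqref{eq:H} and~\eqref{eq:mv}, with $\Xi=\sum_{s<t}P_{t-s-h^2}\zeta_s$,
\[
P_tu_0-u_t\le\sum_{s<t}P_{t-s-h^2}\bigl(\1_{I^c}Pu_s\bigr)+Ch^2\sum_{s<t}P_{t-s-h^2}(v_s+v_s^2)-\Xi .
\]
We bound the three terms on $[-2,3]$.

This interval is at distance at least $1$ from $I^c$. So $p_k(z)\le1/|z|$ shows that the first term is at most $\kk_t$. By~\eqref{eq:mean}, its mean tends to $0$ with $t$, uniformly in $h$.

The second term is at most $Ch^2\sum_{s<t}(t-s)^{-1/2}\langle v_s+v_s^2,1\rangle$. By~\eqref{eq:mean} and~\eqref{eq:L2}, its mean is at most $C\sqrt t$.

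For the third term, Burkholder's inequality and the kernel bounds give $\|\Xi(x)\|_p\le Ct^{1/4}$ and $\|\Xi(x)-\Xi(y)\|_p\le C|x-y|^{1/4}$. Hence $\|\Xi(x)-\Xi(y)\|_p\le Ct^{1/8}|x-y|^{1/8}$. Since $p>8$, Kolmogorov's criterion gives $\E\sup_{[-2,3]}|\Xi|\le Ct^{1/8}$. This proves~\eqref{eq:sup}.
\end{proof}

\end{document}
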